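\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\HSC}{HSC}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}

\title[Curvature in the large and canonical bundle]{Nonpositive curvature in the large and positivity of the canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Holomorphic sectional curvature, Brody curve, holomorphic disc, canonical bundle}
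\subjclass{Primary: 32Q15; Secondary: 32Q05, 32Q45.}

\begin{abstract}
We extend the ampleness theorem of Diverio and Trapani to manifolds on which no pointwise sign of the curvature is assumed. It is enough that the derivatives of holomorphic discs satisfy Jensen's inequality up to an additive constant. Under this condition the canonical bundle of a compact complex manifold is ample if the manifold is K\"ahler and its Brody curves are not dense, or if the manifold, K\"ahler or not, is hyperbolic at a single point.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a connected compact Hermitian manifold of dimension $n\ge1$, and let $\HSC_\omega$ be the holomorphic sectional curvature of its Chern connection. By a \emph{disc} we mean a holomorphic map to $X$ from a neighborhood of the closed unit disc $\overline\D$. We write $d\sigma$ for the normalized arc length on $\T=\partial\D$. Since curvature decreases on complex submanifolds, every disc $f$ satisfies
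\begin{equation}\label{eq:ahlfors}
\partial_z\partial_{\bar z}\log|f'|_\omega^2\ge-\HSC_\omega(f,[f'])\,|f'|^2_\omega\qquad\text{where }f'\ne0.
\end{equation}
Thus $\HSC_\omega\le0$ makes $\log|f'|_\omega$ subharmonic.

Wu and Yau \cite{WY16} in the projective case, and Tosatti and Yang \cite{TY17} in general, proved that $K_X$ is ample if $\omega$ is K\"ahler and $\HSC_\omega<0$. Diverio and Trapani \cite{DT19} (see also \cite{WY16b}) showed that it suffices for $\HSC_\omega$ to be \emph{quasi-negative}, that is, nonpositive everywhere and negative in all directions at one point. Yang and Zheng \cite{YZ19} conjectured that this remains true for any Hermitian metric on any compact complex manifold. Wan \cite{Wan26} proved their conjecture when $X$ is K\"ahler, or more generally in Fujiki's class $\mathcal C$. K\"ahler metrics with $\HSC_\omega\le0$ are now described by a structure theorem \cite{Str26a,Str26b}.

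A second line of results starts from hyperbolicity. Recall that a \emph{Brody curve} is a nonconstant holomorphic map $\C\to X$ with bounded derivative, and that $X$ is hyperbolic if and only if it has none. Kobayashi's conjecture that $K_X$ is then ample was proved in \cite{OAI26a} for K\"ahler manifolds (see also \cite{LSWZ26}), and by Qin and Tian \cite{QT26} in general.

Neither line of results contains the other. There are quasi-negatively curved manifolds which contain abelian varieties \cite{Sar23}, and there are hyperbolic surfaces with no Hermitian metric of nonpositive holomorphic sectional curvature \cite{BG26}. The following condition holds in both situations.

\begin{definition}
We say that $X$ is \emph{nonpositively curved in the large} if there is a constant $C_0$ such that every disc $f$ satisfies
\begin{equation}\label{eq:large}
\log^+|f'(0)|_\omega\le\int_\T\log^+|f'|_\omega\,d\sigma+C_0.
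\end{equation}
We say that $X$ is \emph{hyperbolic at a point} $x$ if $|f'(0)|_\omega$ is bounded on the set of discs with $f(0)=x$.
\end{definition}

Both notions are independent of $\omega$. Condition (\ref{eq:large}) holds with $C_0=0$ if $\HSC_\omega\le0$. It holds if $X$ is hyperbolic, because its left hand side is then bounded. It passes to submanifolds and to products. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a connected compact complex manifold which is nonpositively curved in the large. Suppose that either
\begin{itemize}
\item[(i)] $X$ is K\"ahler and the union of its Brody curves is not dense, or
\item[(ii)] $X$ is hyperbolic at one point.
\end{itemize}
Then $K_X$ is ample, and so $X$ is projective.
\end{theorem}

If $\HSC_\omega\le0$, the function $\log|f'|_\omega$ is subharmonic and bounded above along a Brody curve, hence constant. By (\ref{eq:ahlfors}), Brody curves then avoid the open set where the curvature is negative in all directions. So case (i) contains the theorem of Diverio and Trapani, together with its extension by Wan to Hermitian metrics on K\"ahler manifolds. It is strictly more general: it applies to the product of a manifold from \cite{Sar23} and a surface from \cite{BG26}, which is not hyperbolic and has no metric with $\HSC\le0$.

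Case (ii) has no K\"ahler hypothesis. It contains the ampleness theorem of Qin and Tian, and it shows that on any compact Hermitian manifold with $\HSC_\omega\le0$ one hyperbolic point makes $K_X$ ample. Condition (\ref{eq:large}) cannot be omitted in either case. For (i) this is shown by Winkelmann's blow-up of an abelian threefold, all of whose Brody curves lie in a divisor \cite{Win05}. For (ii), blow up a point of a hyperbolic surface.

Both cases follow from one inequality for volume forms. The idea of obtaining such an inequality by varying an extremal disc along a frame which is orthonormal on the boundary comes from \cite{OAI26a}, and is developed in \cite{LSWZ26,QT26}. From Qin and Tian we also take the idea of replacing the area by a functional of the boundary values, and the formulation in terms of Hermitian metrics with a lower bound on the scalar curvature. Their functional is a Dirichlet energy, which controls the area when $X$ is hyperbolic. Ours is a barrier that confines short boundary arcs to small balls, and (\ref{eq:large}) turns it into control of the whole disc. Case (i) also relies on the numerical abundance theorem of the preprint \cite{OAI26b}. Case (ii) does not.

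We do not prove the conjecture of Yang and Zheng for non-K\"ahler manifolds. By case (ii), it would suffice to show that a quasi-negatively curved manifold is hyperbolic at some point, and we have not been able to do so. The conjecture would also follow from a positive answer to the following question.

\begin{question}
Does case {\rm(i)} of Theorem \ref{thm:main} hold without the K\"ahler assumption?
\end{question}

\section{Reduction to the key inequality}

For a real form $\gamma=i\sum\gamma_{j\bar k}\,dz^j\wedge d\bar z^k$ we write $\gamma(v)=\sum\gamma_{j\bar k}v^j\bar v^k$, and we put $|v|^2=\omega(v)$. For a disc $f$ we set
$$
P_\gamma(f)=\frac1\pi\int_\D\log\frac1{|z|}\,f^*\gamma .
$$
If $f^*\gamma=\ddb\Phi$, Jensen's formula gives $P_\gamma(f)=\int_\T\Phi\,d\sigma-\Phi(0)$. For a Hermitian metric $g$ we put
$$
\theta_g=-\Ric(g)=\ddb\log\det(g_{j\bar k}),
$$
which is the curvature form of the induced metric on $K_X$. The next statement, proved in Section \ref{sec:key}, is what we call the key inequality.

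\begin{theorem}\label{thm:key}
Let $X$ be nonpositively curved in the large. Let $x\in X$, let $\lambda>0$, and let $\beta$ be a smooth closed real $(1,1)$-form such that
$$
M:=\sup_{f(0)=x}\bigl(\lambda|f'(0)|^2-P_\beta(f)\bigr)<+\infty .
$$
Then every Hermitian metric $g$ with $\tr_g(\theta_g+\beta)\le n$ on $X$ satisfies
\begin{equation}\label{eq:key}
g^n\ge\lambda^ne^{-M}\,\omega^n\qquad\text{at the point }x.
\end{equation}
\end{theorem}

From now on $X$ is nonpositively curved in the large. We use this only through the following two estimates.

\begin{lemma}\label{lem:two}
There is a constant $C_1$ such that every disc $f$ satisfies
\begin{align}
|f'(z)|&\le C_1\max\Bigl(\frac1{1-|z|},\ \sup_\T|f'|\Bigr)&&\text{for }|z|<1,\label{eq:mp}\\
|f'(z)|^2&\le C_1\bigl(1+P_\omega(f)\bigr)&&\text{for }|z|\le1/4.\label{eq:mv}
\end{align}
Moreover, $X$ contains no rational curve.
\end{lemma}

\begin{proof}
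Put $S=\sup_\T|f'|$ and $s=1-|z|^2$. Apply (\ref{eq:large}) to $w\mapsto f\bigl((w+z)/(1+\bar zw)\bigr)$. This gives
$$
\log^+\bigl(s|f'(z)|\bigr)\le C_0+\log^+(sS)+2\int_\T\log^+\frac1{|1+\bar zw|}\,d\sigma(w).
$$
The function $\log|1+\bar zw|$ has mean zero on $\T$ and is at most $\log2$. Hence the last integral is at most $\log 2$, and (\ref{eq:mp}) follows.

Next, apply (\ref{eq:large}) to $w\mapsto f(z+rw)$, where $|z|\le1/4$ and $1/8\le r\le1/4$. By convexity of the exponential,
$$
r^2|f'(z)|^2\le e^{2C_0}\int_\T\bigl(1+r^2|f'(z+rw)|^2\bigr)\,d\sigma(w).
$$
Integrating in $r$ bounds $|f'(z)|^2$ by a multiple of $1+\int_{|w|\le1/2}f^*\omega$. This gives (\ref{eq:mv}).

Finally, let $h\colon\mathbb P^1\to X$ be nonconstant, with the coordinate chosen so that $h'(0)\ne0$. As $R\to+\infty$, the derivative of $z\mapsto h(Rz)$ tends to infinity at the origin and to zero on $\T$. This contradicts (\ref{eq:mp}).
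\end{proof}

It is therefore enough to prove that $K_X$ is big. Indeed, $X$ is then Moishezon. A Moishezon manifold without rational curves is projective \cite[Corollary 1.4.6]{BCHM10}, and a projective manifold of general type without rational curves has ample canonical bundle \cite[Lemma 2.1]{DT19}.

\begin{lemma}\label{lem:cy}
Suppose that $X$ is K\"ahler and that $c_1(K_X)=0$ in real Bott--Chern cohomology. Then a Brody curve passes through every point of $X$.
\end{lemma}

\begin{proof}
Take $\omega$ to be K\"ahler, and suppose that no Brody curve passes through $x$. We claim that, for every $\varepsilon>0$,
$$
M_\varepsilon:=\sup_{f(0)=x}\bigl(|f'(0)|^2-\varepsilon P_\omega(f)\bigr)<+\infty .
$$
If not, there are discs $f_k$ centered at $x$ with $R_k=|f_k'(0)|\to+\infty$ and $P_\omega(f_k)\le R_k^2/\varepsilon$. By (\ref{eq:mv}), the maps $w\mapsto f_k(w/R_k)$ have uniformly bounded derivative on $\{|w|\le R_k/4\}$. Their derivative has norm one at the origin. A subsequence converges to a Brody curve through $x$, which proves the claim.

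Since $c_1(K_X)=0$, there is a conformal multiple $g$ of $\omega$ with $\theta_g=0$. After multiplying it by a constant, we have $\tr_g\omega\le n$. For $s>0$, apply Theorem \ref{thm:key} to the metric $sg$, with $\beta=s\omega$ and $\lambda=s/\varepsilon$. Then $M=sM_\varepsilon/\varepsilon$, and we obtain
$$
g^n\ge\varepsilon^{-n}e^{-sM_\varepsilon/\varepsilon}\,\omega^n\qquad\text{at }x.
$$
Letting first $s\to0$ and then $\varepsilon\to0$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case {\rm(i)}]
A compact K\"ahler manifold without rational curves has nef canonical bundle, by \cite[Theorem 1.1]{Ou25} and \cite[Theorem 1.3]{CH20}. We now use the main theorem of \cite{OAI26b}, with zero boundary and zero nef part: if the canonical bundle of a compact K\"ahler manifold is nef, then its real Bott--Chern class is the class of a semiample $\mathbb Q$-line bundle. Let $\pi\colon X\to Y\subset\mathbb P^N$ be the surjective map defined by a multiple of this bundle.

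Suppose that $\dim Y<n$. A connected component $F$ of a general fiber is a K\"ahler submanifold of positive dimension with trivial normal bundle. Hence $c_1(K_F)=c_1(K_X)|_F=0$. As $F$ inherits (\ref{eq:large}), Lemma \ref{lem:cy} shows that it is covered by Brody curves. The general fibers are dense in $X$, so this contradicts (i).

Thus $\dim Y=n$ and $c_1(K_X)^n>0$. By \cite[Theorem 0.5]{DP04}, $K_X$ is big.
\end{proof}

In case (ii) no fibration is available, and we construct a singular metric on $K_X$ by Perron's method. Put $\theta=\theta_\omega$ and $\theta_\varphi=\theta+\ddb\varphi$ for a function $\varphi$. Call a smooth function $\varphi$ a \emph{strict supersolution} if at each point either $\theta_\varphi$ has a negative eigenvalue or $\theta_\varphi^n<e^\varphi\omega^n$. This is an open condition on the pair $(\varphi,\theta_\varphi)$, and it persists when the form $\theta_\varphi$ is decreased. Let $\mathcal S$ be the set of strict supersolutions on $X$. It contains all large constants.

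\begin{lemma}\label{lem:lower}
If $|f'(0)|\le\rho$ for all discs centered at $x$, then $\varphi(x)\ge-\rho^2$ for all $\varphi\in\mathcal S$.
\end{lemma}

\begin{proof}
At each point there is a positive form $g$ with $g^n=e^\varphi\omega^n$ and $\tr_g\theta_\varphi<n$. This is clear if $\theta_\varphi$ has a negative eigenvalue. Otherwise the infimum of the trace over such $g$ is $n(\theta_\varphi^n/e^\varphi\omega^n)^{1/n}<n$. By continuity, smooth metrics with these two properties exist locally.

Glue their inverses by a partition of unity. The trace inequality is preserved, and the concavity of $\det^{1/n}$ gives $g^n\le e^\varphi\omega^n$. Multiplying $g$ by a smooth function $\ge1$ restores equality and keeps the trace below $n$. For the resulting metric, $\theta_g=\theta_\varphi$. Now apply Theorem \ref{thm:key} with $\beta=0$ and $\lambda=1$.
\end{proof}

\begin{lemma}\label{lem:min}
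Let $\varphi\in\mathcal S$, let $V\subset X$ be open, and let $q$ be a strict supersolution near $\overline V$ with $q>\varphi$ on $\partial V$. For every $\eta>0$ there is $\tilde\varphi\in\mathcal S$ with $\tilde\varphi\le\min(\varphi,q)+\eta$ on $\overline V$.
\end{lemma}

\begin{proof}
Add to $q$ a constant in $(0,\eta)$, chosen by Sard's theorem so that $0$ is a regular value of $\psi=\varphi-q$. Take a smooth function $\mu$ with $\mu(s)=\min(s,0)$ for $|s|\ge1$ and $\mu''<0$ on $(-1,1)$. For small $\varepsilon>0$, put $\tilde\varphi=q+\varepsilon\mu(\psi/\varepsilon)$ on $V$ and $\tilde\varphi=\varphi$ elsewhere. This function is smooth, and it is at most $\min(\varphi,q)$ on $\overline V$.

It equals $\varphi$ or $q$ except on the part of $V$ where $|\psi|<\varepsilon$. There it is within $2\varepsilon$ of both, and
$$
\theta_{\tilde\varphi}=\mu'\theta_\varphi+(1-\mu')\theta_q+\varepsilon^{-1}\mu''\,i\partial\psi\wedge\bar\partial\psi .
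$$
By compactness and openness there is $\alpha>0$ such that, for all small $\varepsilon$, $\tilde\varphi$ is a strict supersolution where $\mu'\le\alpha$ or $\mu'\ge1-\alpha$. At the remaining points, $-\mu''$ and $|\partial\psi|$ have positive lower bounds independent of $\varepsilon$. So $\theta_{\tilde\varphi}$ has a negative eigenvalue there once $\varepsilon$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} in case {\rm(ii)}]
The function $u=\inf_{\varphi\in\mathcal S}\varphi$ is upper semicontinuous. By Lemma \ref{lem:lower}, it is finite at the hyperbolic point. We claim that $u$ is a viscosity subsolution in the sense of \cite{EGZ11}: if $q$ is smooth near a point $y$, with $q\ge u$ and $q(y)=u(y)$, then
$$
\theta_q\ge0\quad\text{and}\quad\theta_q^n\ge e^q\omega^n\qquad\text{at }y.
$$
Suppose not, and take coordinates $z$ centered at $y$. For small $\alpha,r>0$, the function $q_1=q+\alpha(|z|^2-r^2/2)$ is a strict supersolution near the closure of $V=\{|z|<r\}$. We have $q_1>u$ on $\partial V$ and $q_1(y)<u(y)$. By compactness, the minimum of finitely many elements of $\mathcal S$ is less than $q_1$ on $\partial V$. Repeated use of Lemma \ref{lem:min}, with $X$ as the open set, gives a single $\varphi\in\mathcal S$ with $\varphi<q_1$ on $\partial V$. One more use gives $\tilde\varphi\in\mathcal S$ with $\tilde\varphi(y)<u(y)$, which is impossible.

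In a coordinate ball, $v=u+\log\det(\omega_{j\bar k})$ is therefore a viscosity subsolution of $(v_{j\bar k})\ge0$ and $\det(v_{j\bar k})\ge e^v$. The first condition means that $v$ is plurisubharmonic or identically $-\infty$ (see \cite[\S1]{EGZ11}). As $X$ is connected, $T=\theta+\ddb u$ is a closed positive current.

To estimate its absolutely continuous part $T_{ac}$, consider on a smaller ball the sup-convolutions $v_\varepsilon(z)=\sup_w\bigl(v(w)-|z-w|^2/\varepsilon\bigr)$. They are semiconvex and decrease to $v$. If a function touches $v_\varepsilon$ from above at $z$, then a translate of it, plus a constant, touches $v$ from above at a point $w$ with $v(w)\ge v(z)$. Let $H$ be a constant positive Hermitian matrix of determinant one. By Alexandrov's theorem and the arithmetic-geometric mean inequality,
$$
\sum H^{j\bar k}(v_\varepsilon)_{j\bar k}\ge ne^{v/n}
$$
almost everywhere. By semiconvexity this also holds in the sense of distributions. Let $\varepsilon\to0$, take absolutely continuous parts, and let $H$ run through a countable dense set. We obtain $T_{ac}^n\ge e^u\omega^n$ almost everywhere, so $\int_XT_{ac}^n>0$.

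By Popovici's theorem \cite[Theorem 1.3]{Pop08}, a line bundle on a compact complex manifold is big if it has a singular metric whose curvature current $T$ is positive and satisfies $\int_XT_{ac}^n>0$. Hence $K_X$ is big.
\end{proof}

\section{Proof of the key inequality}\label{sec:key}

Fix $x,\lambda,\beta,g$ as in Theorem \ref{thm:key}, and put $\gamma=\theta_g+\beta$. We shall nearly minimize $P_\gamma(f)-\lambda|f'(0)|^2$ among discs which oscillate little at the scale $1/L$, and then let the integer $L$ tend to infinity. The letter $C$ denotes constants depending only on $X,\omega,g,\beta$, and $C_L$ denotes constants which may also depend on $L$. None of them depends on the disc.

Let $d$ be the distance of $\omega$, normalized so that $|f'|$ is the local Lipschitz constant of a disc $f$. Fix a finite atlas whose charts are relatively compact in larger ones. Choose $r_1>0$, smaller than the injectivity radius, so that every ball of radius $3r_1$ lies in one of these charts. Put
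$$
\osc_L(f)=\sup\bigl\{d(f(z),f(z')):z,z'\in\overline\D,\ |z-z'|\le1/L\bigr\},
$$
and define $\osc^\partial_L(f)$ in the same way with $z,z'\in\T$.

The first lemma says that a bound on the oscillation improves by itself when the boundary values oscillate little. This is why a barrier on the boundary will be enough.

\begin{lemma}\label{lem:osc}
There are $r_0\in(0,r_1)$ and $L_0$ such that, for $L\ge L_0$, every disc with $\osc_L(f)\le r_1$ and $\osc_L^\partial(f)\le4r_0$ satisfies $\osc_L(f)\le r_1/2$.
\end{lemma}

\begin{proof}
Otherwise there are $L_k\to+\infty$ and discs $f_k$ with
$$
r_1/2<\osc_{L_k}(f_k)\le r_1\qquad\text{and}\qquad\osc^\partial_{L_k}(f_k)\to0 .
$$
We first show that, for every fixed $A$,
\begin{equation}\label{eq:collar}
\sup_{\zeta\in\T}\ \operatorname{diam}f_k\bigl(\{z\in\overline\D:|z-\zeta|\le A/L_k\}\bigr)\to0 .
\end{equation}
After rotations and passage to a subsequence, it suffices to treat $\zeta=1$, assuming that $f_k(1)$ converges to a point $p$. The maps $h_k(w)=f_k(1+w/L_k)$ are defined on the discs $\Omega_k=\{|w+L_k|\le L_k\}$, which exhaust the left half-plane. On bounded parts of $\partial\Omega_k$ they converge uniformly to $p$.

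Let $w_k\in\partial\Omega_k$ be a bounded sequence. For large $k$, $h_k$ maps $\Omega_k\cap\{|w-w_k|<1\}$ into a fixed chart around $p$. Seen from the points with $|w-w_k|<1/2$, the arc of $\partial\Omega_k$ has harmonic measure bounded below in this domain. The two-constants theorem then gives $h_k\to p$ uniformly on those points. Moreover, the $h_k$ form a normal family on the half-plane by Montel's theorem. By the identity principle, all its limits are equal to $p$. This proves (\ref{eq:collar}).

Now take $A=\max(1,4C_1/r_1)$. By (\ref{eq:collar}), used with $2A$, and the Cauchy estimates, $|f_k'|=o(L_k)$ uniformly on the circle of radius $1-A/L_k$. Applying (\ref{eq:mp}) inside this circle, we find
$$
|f_k'(z)|\le\bigl(r_1/4+o(1)\bigr)L_k\qquad\text{for }|z|\le1-2A/L_k .
$$
Pairs of points not contained in this last disc are covered by (\ref{eq:collar}), used with $2A+1$. Hence $\osc_{L_k}(f_k)\le r_1/4+o(1)$, a contradiction.
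\end{proof}

For each $L$, fix a finite cover of $\{|z|\le2\}$ by open discs $V_k$ of diameter $1/L$, and a subordinate partition of unity of the form $\chi_k=\phi_k^2$ with $\phi_k$ smooth. If $\osc_L(f)\le r_1$, then $f$ maps $V_k\cap\overline\D$ into a ball of radius $r_1$. We denote by $\kappa_k$ a chart of the atlas which contains the concentric ball of radius $3r_1$.

\begin{lemma}\label{lem:frame}
Let $\osc_L(f)\le r_1$ and $0<\delta<1/2$. Then $P_\omega(f)\le C_L$. Moreover, $f^*T_X$ has a holomorphic frame $e_1,\dots,e_n$ near $\overline\D$ such that:
\begin{itemize}
\item[(a)] on $\T$, its Gram matrix for $g$ lies between $(1-\delta)I$ and $(1+\delta)I$;
\item[(b)] on $\overline\D$, the frame and its dual are bounded by $C_L$;
\item[(c)] $\displaystyle\sum_j|e_j(0)|^2\ge n(1-\delta)\Bigl(\frac{\omega^n}{g^n}(f(0))\Bigr)^{1/n}e^{-P_{\theta_g}(f)/n}$.
\end{itemize}
\end{lemma}

\begin{proof}
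The maps $w_k=\kappa_k\circ f$ are uniformly bounded. By the Cauchy--Schwarz inequality,
$$
\partial_z\partial_{\bar z}\bigl(\phi_k^2|w_k|^2\bigr)\ge\tfrac12\phi_k^2|w_k'|^2-C_L .
$$
So, for suitable constants, $\psi=C\sum\chi_k|w_k|^2+C_L|z|^2$ satisfies $\ddb\psi\ge f^*\omega$ and $|\psi|\le C_L$ on $\overline\D$. Jensen's formula gives $P_\omega(f)\le C_L$.

The bundle $f^*T_X$ is holomorphically trivial near $\overline\D$. By the Wiener--Masani factorization (\cite{WM57}, \cite[Proposition 6.1]{BR03}), it has a frame which is continuous on $\overline\D$, holomorphic on $\D$ and $g$-orthonormal on $\T$. Write this frame as a matrix $A(z)$ in a trivialization, and replace $A(z)$ by $A(rz)$ with $r<1$ close to $1$. This gives (a).

The curvature of $g$ is bounded. Hence $\log|s|_g^2+C\psi$ is subharmonic for every nonzero holomorphic section $s$ of $f^*T_X$ or of its dual, and the maximum principle gives (b).

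Finally, let $G$ be the Gram matrix of the frame for $g$. Then $\ddb\log\det G=f^*\theta_g$, so $\det G(0)\ge(1-\delta)^ne^{-P_{\theta_g}(f)}$ by Jensen's formula. The Gram determinant for $\omega$ is $(\omega^n/g^n)\det G$, and the arithmetic-geometric mean inequality gives (c).
\end{proof}

Next we deform $f$ along this frame. Since we shall work with approximate minimizers, the size of the deformation must not depend on the disc.

\begin{lemma}\label{lem:deform}
There is $\tau_L>0$ with the following property. Let $\osc_L(f)\le r_1/2$, let $(e_j)$ be a frame as in Lemma \ref{lem:frame}, and let $m$ be a holomorphic function near $\overline\D$ with $|m|\le1$ on $\overline\D$. Then there are an open disc $D\supset\overline\D$ and holomorphic maps $F_j\colon D\times\{|\tau|<\tau_L\}\to X$ such that
$$
\partial_\tau F_j(z,0)=m(z)e_j(z),\qquad d\bigl(F_j(z,\tau),f(z)\bigr)\le C_L|\tau|\,|m(z)| .
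$$
\end{lemma}

\begin{proof}
Choose $D$ so close to $\D$ that all the data are holomorphic near $\overline D$ and the bounds on the oscillation, on the frame and on $m$ hold on $\overline D$ up to a factor $2$. View the frame as an isomorphism $e(z)\colon\C^n\to T_{X,f(z)}$. For $z\in V_k\cap\overline D$ and $d(p,f(z))<r_1$, put
$$
\Lambda_k(z,p)=\bigl(d\kappa_k\circ e(z)\bigr)^{-1}\bigl(\kappa_k(p)-\kappa_k(f(z))\bigr)\in\C^n,
$$
and let $\Lambda=\sum_k\chi_k(z)\Lambda_k$. Each $\Lambda_k$ is holomorphic in $(z,p)$.

For fixed $z$, the maps $\Lambda_k(z,\cdot)$ and $\Lambda(z,\cdot)$ are holomorphic and bounded by $C_L$. They vanish at $f(z)$, where their differential is $e(z)^{-1}$. Hence $\Lambda(z,\cdot)$ has an inverse $E(z,\cdot)$ on a ball $\{|w|<1/C_L\}$. This inverse is smooth in $z$ and holomorphic in $w$, and it satisfies $\partial_wE(z,0)=e(z)$ and $d(E(z,w),f(z))\le C_L|w|$. Put
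$$
Q(z,w)=\sum_k\partial_{\bar z}\chi_k(z)\,\Lambda_k\bigl(z,E(z,w)\bigr).
$$
This is holomorphic in $w$. Since $\Lambda_k(z,E(z,w))=w+O(|w|^2)$ and $\sum\partial_{\bar z}\chi_k=0$, we have $|Q|\le C_L|w|^2$.

For a smooth map $w(z)$, put $h(z)=E(z,w(z))$. Differentiating $w=\Lambda(z,h)$ gives
$$
\partial_{\bar z}w=Q(z,w)+\partial_p\Lambda\cdot\partial_{\bar z}h .
$$
So $h$ is holomorphic as soon as $\partial_{\bar z}w=Q(z,w)$.

We look for a solution of the form $w=m\xi$. The function $\widehat Q(z,\xi)=Q(z,m\xi)/m$ extends smoothly across the zeros of $m$. It is holomorphic in $\xi$ and bounded by $C_L|\xi|^2$. Let $\mathcal T$ be the Cauchy--Green operator of $D$, whose norm on $C^0(\overline D)$ is at most $4$, and let $b_j$ be the $j$-th standard basis vector of $\C^n$. If $\tau_L$ is small and $|\tau|<\tau_L$, then
$$
\xi\longmapsto\tau b_j+\mathcal T\widehat Q(\cdot,\xi)
$$
is a contraction of the ball of radius $2\tau_L$ in $C^0(\overline D,\C^n)$. Its fixed point $\xi_\tau$ is holomorphic in $\tau$, being a uniform limit of holomorphic iterates. It is smooth on $D$ by elliptic regularity, and $|\xi_\tau-\tau b_j|\le C_L|\tau|^2$. The map $F_j(z,\tau)=E(z,m(z)\xi_\tau(z))$ has the required properties.
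\end{proof}

We can now set up the variational problem. Let $L\ge L_0$, and divide $\T$ into $L$ equal closed arcs $I_1,\dots,I_L$. Let $f$ be a disc and $y=(y_1,\dots,y_L)\in X^L$. Call the pair $(f,y)$ \emph{admissible} if
$$
f(0)=x,\qquad\osc_L(f)\le r_1,\qquad d(f(\zeta),y_k)<r_0\quad\text{for all $k$ and }\zeta\in I_k .
$$
Then $\osc^\partial_L(f)\le4r_0$, so in fact $\osc_L(f)\le r_1/2$ by Lemma \ref{lem:osc}. For $\zeta\in I_k$, put $t(\zeta)=d(f(\zeta),y_k)^2/r_0^2<1$. Define
$$
B(f,y)=\int_\T\frac{t^2}{1-t}\,d\sigma,\qquad J(f,y)=P_\gamma(f)-\lambda|f'(0)|^2+B(f,y).
$$
Let $J_L$ be the infimum of $J$ over admissible pairs. It is finite, because $P_\omega(f)\le C_L$ by Lemma \ref{lem:frame} and $|f'(0)|\le C_L$ by the Cauchy estimates. The constant disc shows that $J_L\le0$. Finally, put
$$
c=\lambda\Bigl(\frac{\omega^n}{g^n}(x)\Bigr)^{1/n},
$$
so that (\ref{eq:key}) reads $c\le e^{M/n}$.

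\begin{lemma}\label{lem:second}
Let $\delta>0$ be small enough in terms of $L$, and let $(f,y)$ be an admissible pair with $J(f,y)\le J_L+\delta^3$. Then, with $B=B(f,y)$,
$$
c\,e^{-P_{\theta_g}(f)/n}\le(1+C_L\delta)\bigl(1+C\sqrt B\bigr)^7 .
$$
\end{lemma}

\begin{proof}
We have $\int_\T t\,d\sigma\le\sqrt B$ and $(1-t)^{-1}=1+t+t^2/(1-t)$. By concavity of the logarithm,
$$
-\int_\T\log(1-t)\,d\sigma\le\log\bigl(1+\sqrt B+B\bigr)\le2\log\bigl(1+\sqrt B\bigr).
$$
Choose a real trigonometric polynomial which is at most $3\log(1-t)$ on each closed arc, and whose mean is within $\delta$ of the mean of $3\log(1-t)$. Write it as $\log|a|^2$ on $\T$, where $a$ is the exponential of a polynomial in $z$. Then
\begin{equation}\label{eq:outer}
|a|^2\le(1-t)^3\ \text{ on }\T,\qquad|a(0)|^2\ge e^{-\delta}\bigl(1+\sqrt B\bigr)^{-6}.
\end{equation}
Take the frame of Lemma \ref{lem:frame} and the maps $F_j$ of Lemma \ref{lem:deform}, with $m=za$. Put $f_{j,\tau}=F_j(\cdot,\tau)$ for $|\tau|\le\delta$.

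These discs are centered at $x$, since $m(0)=0$. They lie within $C_L\delta$ of $f$, so $\osc_L(f_{j,\tau})\le r_1$. The function $t_{j,\tau}$ attached to the pair $(f_{j,\tau},y)$ satisfies
\begin{equation}\label{eq:t}
|t_{j,\tau}-t|\le C_L\delta|a|\le C_L\delta(1-t)\le\tfrac12(1-t).
\end{equation}
Hence $(f_{j,\tau},y)$ is admissible. Moreover, for $\zeta\in\T$, the Cauchy estimates in a chart around $f(\zeta)$ give
\begin{equation}\label{eq:velocity}
\bigl|\partial_\tau F_j(\zeta,\tau)-\zeta a(\zeta)e_j(\zeta)\bigr|\le C_L\delta|a(\zeta)| .
\end{equation}
We now estimate the variation of the three terms of $J$.

The form $F_j^*\gamma$ is closed on a bidisc, so it has a potential there. Apply Jensen's formula in $z$, and recall that $F_j(0,\tau)$ is constant. With (\ref{eq:velocity}) we get
$$
\partial_\tau\partial_{\bar\tau}P_\gamma(f_{j,\tau})=\int_\T\gamma(\partial_\tau F_j)\,d\sigma\le\int_\T|a|^2\gamma(e_j)\,d\sigma+C_L\delta .
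$$
We have $|a|\le1$ and $\tr_g\gamma\le n$. By Lemma \ref{lem:frame}(a), the sum over $j$ of the right hand sides is at most $n+C_L\delta$.

For the barrier, consider $s=d(\cdot,y_k)^2/r_0^2$ on the ball $\{s<1\}$. There $\ddb s\le C\omega$ and $|\partial s|^2\le Cs$. Therefore
$$
\ddb\frac{s^2}{1-s}=\frac{s(2-s)}{(1-s)^2}\,\ddb s+\frac{2}{(1-s)^3}\,i\partial s\wedge\bar\partial s\le\frac{Cs}{(1-s)^3}\,\omega .
$$
By (\ref{eq:outer}), (\ref{eq:t}) and (\ref{eq:velocity}), the denominator is absorbed by $|a|^2$. Since $|e_j|\le C$ on $\T$, we obtain
$$
\partial_\tau\partial_{\bar\tau}B(f_{j,\tau},y)\le C\int_\T t\,d\sigma+C_L\delta\le C\sqrt B+C_L\delta .
$$
Note that the constant in front of $\sqrt B$ does not depend on $L$.

Lastly, $f_{j,\tau}'(0)\in T_{X,x}$ is a holomorphic function of $\tau$, and its derivative at $\tau=0$ is $a(0)e_j(0)$. So the mean of $|f_{j,\tau}'(0)|^2$ over the circle $\{|\tau|=\delta\}$ is at least $|f'(0)|^2+\delta^2|a(0)|^2|e_j(0)|^2$.

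Average the inequality $J_L\le J(f_{j,\tau},y)$ over this circle and sum over $j$. The three estimates give
$$
nJ_L\le nJ(f,y)+\delta^2\Bigl(n+C\sqrt B+C_L\delta-\lambda|a(0)|^2\sum_j|e_j(0)|^2\Bigr).
$$
As $J(f,y)\le J_L+\delta^3$, it follows that
$$
\lambda|a(0)|^2\sum_j|e_j(0)|^2\le n+C\sqrt B+C_L\delta .
$$
The lemma now follows from (\ref{eq:outer}) and Lemma \ref{lem:frame}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
By the definition of $M$, every admissible pair satisfies
$$
P_{\theta_g}(f)\le J(f,y)+M-B(f,y).
$$
For each $L\ge L_0$, apply Lemma \ref{lem:second} with $\delta$ small enough in terms of $L$. We obtain an admissible pair $(f_L,y_L)$ with $J(f_L,y_L)\le J_L+1/L$ such that $B_L=B(f_L,y_L)$ satisfies
\begin{equation}\label{eq:final}
c\,e^{(B_L-J_L-M)/n}\le\Bigl(1+\frac1L\Bigr)\bigl(1+C\sqrt{B_L}\bigr)^7 .
\end{equation}
We use this inequality twice.

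First, the function $e^{-B/n}(1+C\sqrt B)^7$ is bounded for $B\ge0$. So (\ref{eq:final}) bounds $J_L$ from below, uniformly in $L$. Put
$$
J_\infty=\inf_{f(0)=x}\bigl(P_\gamma(f)-\lambda|f'(0)|^2\bigr),
$$
the infimum being over all discs centered at $x$. Given such a disc $f$, choose $y_k\in f(I_k)$. The pair $(f,y)$ is admissible for large $L$, and $B(f,y)\to0$ as $L\to+\infty$. Hence $\limsup J_L\le J_\infty$. In particular, $J_\infty$ is finite. On the other hand,
$$
J_\infty+B_L\le J(f_L,y_L)\le J_L+1/L ,
$$
and therefore $B_L\to0$.

Now return to (\ref{eq:final}). Since $J_L\le0$ and $B_L\to0$, in the limit it gives $c\,e^{-M/n}\le1$. This is (\ref{eq:key}).
\end{proof}

\begin{remark}
The key inequality is an equality for a flat torus with $g=\beta=\omega$ and $\lambda=1$, in which case $M=0$.
\end{remark}

\begin{remark}
No K\"ahler hypothesis was used in this section. In case (i) it serves two purposes. It provides the fibration $\pi$. It also makes $\omega$ closed, so that the functional $P_\omega$ of (\ref{eq:mv}) can play the role of $P_\beta$ in Lemma \ref{lem:cy}. We know of no substitute for the latter on a general Hermitian manifold, even when $K_X$ is trivial.
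\end{remark}

\end{document}
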